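# Hermitian-Yang-Mills connections on $\mathbb C^n$ with Euclidean energy growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the admissible Hermitian-Yang-Mills connections on $\mathbb C^n$ whose energy on the ball of radius $R$ is $O(R^{2n-4})$. They correspond bijectively to filtered reflexive modules over the polynomial ring which are polystable at infinity, together with a cone metric. No pointwise curvature decay is assumed. In particular, every such connection is algebraic and converges to a unique tangent cone at infinity at a polynomial rate.

## 1. Introduction

A theorem of Donaldson [D1] identifies framed instantons on $\mathbb C^2$ with holomorphic bundles on $\mathbb P^2$ trivialized along a line. On $\mathbb C^n$ with $n\ge3$, a Hermitian-Yang-Mills (HYM) connection of finite energy is flat. The natural condition there is *Euclidean energy growth*:
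$$\sup_{R>0}R^{4-2n}\int_{B_R}|F|^2<\infty .$$
By the monotonicity formula, it holds for every blow-up limit of a sequence of HYM connections with bounded energy. These connections are therefore the models for the formation of singularities, and one wants an algebraic description of all of them. The difficulty is that the cone at infinity may be singular, and that energy may concentrate along a cone of codimension two. In this paper we give such a description.

Let $n\ge2$ and $A=\mathbb C[z_1,\dots,z_n]$. An *admissible HYM metric* on a reflexive sheaf $\mathcal E$ over $\mathbb C^n$ is a smooth metric $H$ on the locally free locus with $\Lambda F_H=0$ and $F_H\in L^2_{loc}(\mathbb C^n)$. To state the theorem we need three definitions.

**Definition 1.1.** A *filtered module* is a finitely generated reflexive $A$-module $M\neq0$ with a function $\deg:M\setminus\{0\}\to\mathbb R$ (and $\deg0=-\infty$) such that:

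1. $\deg(s+s')\le\max(\deg s,\deg s')$, and $\deg(fs)=\deg f+\deg s$ for $f\in A$;
2. there are $s_1,\dots,s_m\in M$ such that each $s\in M$ is a sum $\sum f_as_a$ with $\deg f_a+\deg s_a\le\deg s$.

We also write $M$ for the associated analytic sheaf. Put $\operatorname{Gr}M=\bigoplus_dM_{\le d}/M_{<d}$, and let $\bar s\in\operatorname{Gr}M$ be the symbol of $s$. For $\alpha\in[0,1)$, the part of $\operatorname{Gr}M$ with degrees in $\alpha+\mathbb Z$ defines a sheaf on $\mathbb P^{n-1}$. Let $\mathcal G_\alpha$ be its double dual, normalized so that elements of degree $\alpha+k$ are sections of $\mathcal G_\alpha(k)$.

**Definition 1.2.** $M$ is *polystable at infinity* if every nonzero $\mathcal G_\alpha$ is slope polystable of slope $\alpha$.

In this case each $\mathcal G_\alpha$ has admissible Hermitian-Einstein metrics $H_\alpha$ for the Fubini-Study metric [BS]. If $\pi$ is the projection to $\mathbb P^{n-1}$, then
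$$H_\infty=\bigoplus_\alpha|z|^{2\alpha}\pi^*H_\alpha$$
is an admissible HYM metric on $(\operatorname{Gr}M)^{**}$. We call it a *cone metric*. Let $Z$ be the union of the origin and the locus where $\operatorname{Gr}M$ is not locally free.

**Definition 1.3.** A metric $H$ on $M$ is *asymptotic to* $H_\infty$ if for all nonzero $s,s'\in M$ we have $|s|_H\le C_s(1+|z|)^{\deg s}$ and
$$R^{-\deg s-\deg s'}H(s,s')(Rz)\longrightarrow H_\infty(\bar s,\bar s')(z)\qquad(R\to\infty)\tag{1.1}$$
locally uniformly on $\mathbb C^n\setminus Z$.

Our main result is the following.

**Theorem 1.4.**

1. *Let $M$ be polystable at infinity and let $H_\infty$ be a cone metric. There is a unique admissible HYM metric $H$ on $M$ asymptotic to $H_\infty$. It has Euclidean energy growth, and the error in (1.1) is $O(R^{-\delta})$ for some $\delta>0$. Moreover $M$ is the module of holomorphic sections of polynomial growth, and $\deg$ is the order of growth.*
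2. *Every admissible HYM pair $(\mathcal E,H)$ on $\mathbb C^n$ with Euclidean energy growth arises in this way, from a triple $(M,\deg,H_\infty)$ which is unique up to isomorphism.*

**Corollary 1.5.**

1. *An admissible HYM pair with Euclidean energy growth is algebraic. Its tangent connection at infinity is unique, namely $((\operatorname{Gr}M)^{**},H_\infty)$.*
2. *A filtered module is the module of sections of polynomial growth of such a pair if and only if it is polystable at infinity.*

We outline the proof. For existence we take up the scheme of J. Zhang [Z], which builds on [Si, M]. There a Hermitian-Einstein metric on the divisor at infinity, twisted by a radial factor, gives a good initial metric. Dirichlet problems are solved on an exhaustion, and a weighted mean value inequality gives the uniform estimate. In our setting the object on the divisor is a singular sheaf, and the initial metric has no useful curvature bound near $Z$. We prove a mean value inequality which needs only $C^0$ information (Proposition 4.1).

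For the converse, we construct holomorphic sections along a bubbling sequence by counting jumping lines (Lemma 6.1). A three circle argument turns them into sections of polynomial growth. We then apply Proposition 4.1 to $H$ and its own dilates, which forces polystability.

We now compare with earlier work. For $n=2$ the theorem is that of [D1]. Bando [B] proved existence when the restriction to the divisor at infinity is a polystable *vector bundle*. His theorem covers more general asymptotically conical manifolds, whereas we treat only flat $\mathbb C^n$. Y. Li [L] used a monad ansatz to construct an example on $\mathbb C^3$ whose energy concentrates along a line. Chen and Sun [CS1, CS2] determined tangent cones at a *point*, where the sheaf and its sections are given in advance and strictly semistable sheaves do occur. The absence of semistability at infinity is the analogue of a theorem of Sun and Zhang [SZ] for Calabi-Yau metrics. To our knowledge, for $n\geq 3$ neither a general existence theorem nor algebraicity was known without curvature decay.

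Several tools are borrowed. The degree function and the three circle lemma follow [DS, CS1]. The passage from large balls to global sections follows Ding's construction of harmonic functions [Di]. Counting charge by jumping lines is classical [H], and the Bott-Chern computation in Lemma 5.3 goes back to [Si].

Sections 2 and 3 contain the algebraic and analytic preliminaries. Section 4 proves the mean value inequality, and Section 5 proves existence. Sections 6 and 7 prove the converse. Section 8 gives examples.

### Notations and conventions

- $r$ is the rank, $\omega$ is the flat Kähler form, and $\Delta$ is the Euclidean Laplacian. Subharmonic means $\Delta\ge0$.
- $\operatorname{av}_Y$ is the mean over $Y$, and $\|s\|_R^2=\operatorname{av}_{B_R}|s|^2$.
- $\mathcal E^R$ and $H^R$ are the pullbacks under $z\mapsto Rz$.
- The positive constants $C$ and $\delta$ may change from line to line.

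## 2. Filtered modules

Fix generators $s_a$ as in Definition 1.1, with degrees $d_a$ and symbols $\sigma_a$. For an $r$-element set $I$ of indices, put $d_I=\sum_{a\in I}d_a$, $s_I=\bigwedge_{a\in I}s_a$ and $\sigma_I=\bigwedge_{a\in I}\sigma_a$. Choose a generator $e$ of the free module $\det M$ and write $s_I=p_Ie$.

On $\{p_I\ne0\}$ the sections $(s_a)_{a\in I}$ form a frame, which we call *the frame $I$*. By Cramer's rule, the coefficients of the other generators in this frame have the form $\pm p_J/p_I$. The common zero set $S$ of the $p_I$ is the singular set of $M$. It has codimension at least three.

**Lemma 2.1.** *$\operatorname{Gr}M$ is torsion free of rank $r$. Let $c=\min_I(d_I-\deg p_I)$, and let $\bar p_I$ be the homogeneous part of $p_I$ of degree $d_I-c$. Then $\sigma_I=\bar p_I\bar e$, where $\bar e$ is a generator of $\det\operatorname{Gr}M$ of degree $c$. In particular the $\bar p_I$ have no common factor.*

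*Proof.* Torsion freeness follows from $\deg(fs)=\deg f+\deg s$. Sections with independent symbols are independent, and $\dim M_{\le d}\ge(r+o(1))d^n/n!$ because $M\supset A^r$. So the rank is $r$.

Fix $I$ with $\sigma_I\ne0$. Then $\deg\sum_{a\in I}f_as_a=\max(\deg f_a+d_a)$. Apply this to $p_Is_b$. The coefficient of $s_a$ in $s_b$ is a rational function of degree at most $d_b-d_a$, and its part of that degree is the coefficient of $\sigma_a$ in $\sigma_b$. Taking determinants gives $c=d_I-\deg p_I$ and $\sigma_J=\bar p_J\bar e$ for all $J$, where $\bar e=\sigma_I/\bar p_I$.

Write $\sigma_J=f_J\bar e_0$, where $\bar e_0$ generates $\det\operatorname{Gr}M$. The $f_J$ are coprime, so $\bar p_J=gf_J$ for a polynomial $g$. The torsion module $M/\bigoplus_{a\in I}As_a$ has associated graded module $\operatorname{Gr}M/\bigoplus_{a\in I}A\sigma_a$. Comparing the coefficients of $d^{n-1}$ in their Hilbert functions gives $\deg p_I=\deg f_I$. Hence $g$ is constant. $\square$

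**In the rest of this section and in Section 4 we assume $c=0$.** Call $I$ *regular* if $\bar p_I\not\equiv0$. For $1\le\lambda<\infty$, the sheaf $M^\lambda$ has generators $s_a^\lambda=\lambda^{-d_a}s_a(\lambda\,\cdot)$. Their minors with respect to $e^\lambda=e(\lambda\,\cdot)$ are $p_I^\lambda=\lambda^{-d_I}p_I(\lambda\,\cdot)$. For $\lambda=\infty$ these symbols mean $(\operatorname{Gr}M)^{**}$, $\sigma_a$, $\bar e$ and $\bar p_I$. There is $\delta_0>0$ such that
$$p_I^\lambda=\bar p_I+O(\lambda^{-\delta_0})\quad\text{on }B_4.\tag{2.1}$$
Put $\rho_\lambda=(\sum_I|p_I^\lambda|^2)^{1/2}$.

**Lemma 2.2.** *There are $D\ge1$ and algebraic sets $V_\lambda$ $(1\le\lambda\le\infty)$ of pure dimension $n-2$ and degree at most $D^2$, with $V_\infty$ a cone, such that $\rho_\lambda\ge C^{-1}\operatorname{dist}(\cdot,V_\lambda)^D$ on $B_4$.*

*Proof.* For regular $I$ let $\tilde p_I(t,z)=t^{d_I}p_I(z/t)$, so that $\tilde p_I(1/\lambda,\cdot)=p_I^\lambda$. Choose linear coordinates $(w,x,y)\in\mathbb C^{n-2}\times\mathbb C\times\mathbb C$ with $Z\cap\{w=0\}=\{0\}$. Then $\mathbb C[t,z]/(\tilde p_I)$ is finite over $\mathbb C[t,w]$. So the ideal $(\tilde p_I)$ contains homogeneous polynomials $P(t,w,x)$ and $Q(t,w,y)$ of some degree $D$, monic in $x$ and in $y$ respectively. Let $V_\lambda$ be their common zero set at $t=1/\lambda$. Moving $x$ and $y$ to the nearest roots gives $\operatorname{dist}(\cdot,V_\lambda)^D\lesssim|P|+|Q|\lesssim\rho_\lambda$. $\square$

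We use two standard facts.

**(P)** For polynomials $q$ of bounded degree with $C^{-1}\le\sup_{B_1}|q|\le C$, the set $\{|q|<t\}$ has measure $O(t^\delta)$ in $\partial B_1$ (Remez inequality). In particular $\log|q|$ is bounded in $L^2(\partial B_1)$.

**(T)** For $t\le1$, the $t$-neighbourhood in $B_4$ of an algebraic set of dimension $k$ and bounded degree is covered by $O(t^{-2k})$ balls of radius $2t$.

## 3. Admissible Hermitian-Yang-Mills metrics

We recall the results that we need.

**Theorem 3.1** ([BS]). *For an admissible HYM metric, every local holomorphic section $s$ has locally bounded norm, and $\log|s|$ is subharmonic across the singular set. The induced metric on the determinant is smooth. A reflexive sheaf on $\mathbb P^{n-1}$ has an admissible Hermitian-Einstein metric if and only if it is polystable.*

**Theorem 3.2** ([D2]; [BS, JW]). *For a holomorphic bundle near the closure of a smoothly bounded domain, each smooth metric on the boundary extends to a unique HYM metric. A sequence of HYM metrics on a trivial bundle, locally uniformly bounded together with their inverses, subconverges in $C^\infty_{loc}$.*

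**Theorem 3.3** ([T, BS]; see [CS1, CS2]). *Let $(\mathcal E_i,H_i)$ be admissible HYM pairs on $\mathbb C^n$ with locally uniformly bounded energy. After passing to a subsequence, there are an admissible HYM pair $(\mathcal E_\infty,H_\infty)$ and an analytic set $\Sigma\supset\operatorname{Sing}\mathcal E_\infty$ of codimension at least two with the following property. On each compact subset of $\mathbb C^n\setminus\Sigma$, the $\mathcal E_i$ are locally free for large $i$, and the connections converge smoothly after unitary identifications.*

We say that holomorphic sections of $\mathcal E_i$ *converge* if they are locally uniformly bounded and converge smoothly off $\Sigma$. The limit extends across $\Sigma$, and inner products converge in $L^1_{loc}$. By Theorem 3.1, sections bounded in $L^2$ on a ball subconverge there.

Suppose $(\mathcal E,H)$ has Euclidean energy growth. Theorem 3.3 applies to $(\mathcal E^{R_i},H^{R_i})$ for any $R_i\to\infty$, and a limit is called a *tangent cone at infinity*. By the monotonicity formula [T], its curvature vanishes on contraction with the radial vector field. Being of type $(1,1)$, it also vanishes on contraction with the rotation field. Decomposing by the holonomy around the $\mathbb C^*$-orbits gives, as in [CS1, Section 2],
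$$(\mathcal E_\infty,H_\infty)=\bigoplus_{\alpha\in[0,1)}(\pi^*\mathcal G_\alpha,|z|^{2\alpha}\pi^*H_\alpha),$$
where $\mathcal G_\alpha$ is polystable of slope $\alpha$ and $H_\alpha$ is admissible Hermitian-Einstein.

Put $\Gamma_{\alpha+k}=H^0(\mathcal G_\alpha(k))$ and $\Gamma=\bigoplus_d\Gamma_d$. This is a finitely generated reflexive graded module, with degrees in $\frac1{r!}\mathbb Z_{\ge0}$. A holomorphic section $\sigma$ on a ball centred at $0$ is a sum of homogeneous sections $\sigma_{(d)}\in\Gamma_d$, and
$$\|\sigma\|_t^2=\sum_d\|\sigma_{(d)}\|_1^2\,t^{2d}.\tag{3.1}$$

## 4. A mean value inequality

For positive hermitian $r\times r$ matrices put
$$U(G,G')=\log\Big(\frac1r\operatorname{tr}(G'^{-1}G)\Big)-\frac1r\log\det(G'^{-1}G)\ \ge0 .$$
If $G$ and $G'$ are HYM metrics written in holomorphic frames, then $U(G,G')$ is subharmonic. Indeed, the first term comes from the norm of a holomorphic homomorphism, and the second is harmonic.

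The function $U$ is invariant under a simultaneous change of frame. For two different changes of frame $K,K'$, put
$$\eta=\|K-K'\|\,\|K^{-1}\|\,(\|G'\|\,\|G'^{-1}\|)^{1/2}.$$
Then $g=K'K^{-1}$ satisfies $(1-\eta)^2G'\le g^*G'g\le(1+\eta)^2G'$ when $\eta\le1/2$. Hence
$$|U(K^*GK,K'^*G'K')-U(G,G')|\le8\eta\qquad\text{if }\eta\le1/2.\tag{4.1}$$

Let $H$ be a metric on $M$, and let $H'$ be a metric on $M^\lambda$ for some $\lambda\in[1,\infty]$. Let $G_I$ and $G'_I$ be the Gram matrices of the respective frames $I$. For regular $I$ put
$$u_I=U(G_I,G_I'),\qquad m_I(R)=\operatorname{av}_{\partial B_R}u_I .$$
Also put
$$W_R=\log\Big(1+\sum_aR^{-2d_a}|s_a|_H^2\Big),\qquad Y(R)=\sup_{B_R}W_R .$$

**Proposition 4.1.** *Let $H$ be HYM on $B_T\setminus S$ and continuous up to $\partial B_T\setminus S$. Assume $|e|_H=1$ and $Y(R)\le\ell\log R$ for $2\le R\le T$, where $\ell\ge1$. Let $H'$ be HYM, with $|e^\lambda|_{H'}=1$ and*
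$$|s_a^\lambda|_{H'}\le C_\varepsilon|z|^{d_a+\varepsilon}\qquad(|z|\ge1,\ \varepsilon>0).$$
*There are $C,\delta,R_0$, depending only on $M$, its generators and the constants $C_\varepsilon$, such that for all regular $I,J$*
$$m_I(R)\le m_J(T)+C\ell R^{-\delta}\qquad(R_0\le R\le T).$$

*Proof.* The function $u_I$ is subharmonic only away from a divisor. We patch the different $u_I$ so that the remaining error lies near a cone of codimension two.

*Step 1: pointwise estimates.* Fix a small $\varepsilon>0$ and write $z=R\zeta$ with $|\zeta|=1$. Divide the $a$-th generator by $R^{d_a}$, which does not change $u_I$. Then
$$\det G_I=|p_I^R(\zeta)|^2,\quad\det G'_I=|p_I^{\lambda R}(\zeta)|^2,\quad\|G_I\|\le R^\ell,\quad\|G_I'\|\lesssim R^{2\varepsilon}.$$
So $\|G_I'^{-1}\|\lesssim R^{2(r-1)\varepsilon}|p_I^{\lambda R}|^{-2}$. Using (P) we obtain
$$u_I\lesssim\ell\log R+\big|\log|p_I^R|\big|+\big|\log|p_I^{\lambda R}|\big|,\qquad(\operatorname{av}_{\partial B_R}u_I^2)^{1/2}\lesssim\ell\log R.\tag{4.2}$$

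Suppose $|\bar p_I(\zeta)|,|\bar p_J(\zeta)|\gtrsim R^{-D\varepsilon}$. The changes of frame from $I$ to $J$ in $M$ and in $M^\lambda$, and their inverses, are $O(R^{D\varepsilon})$. By (2.1) they differ by $O(R^{2D\varepsilon-\delta_0})$. For $\varepsilon$ small and $R$ large, (4.1) gives
$$|u_I-u_J|\lesssim R^{-\delta_0/2}.\tag{4.3}$$
We also require $2D\varepsilon\le\delta_0/4$.

*Step 2: patching.* Let $\varrho$ be a regularized distance to $V_\infty$, so that $|\nabla\varrho|\lesssim1$ and $|\nabla^2\varrho|\lesssim\varrho^{-1}$. Let $\vartheta$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a large fixed $R_*$ put
$$\chi=\vartheta(|z|/R_*)\,\vartheta(|z|^{\varepsilon-1}\varrho).$$
By (T), for $R\ge2R_*$ the set $\{\chi<1\}$ occupies a proportion $O(R^{-4\varepsilon})$ of $\partial B_R$. Moreover $|\nabla^k\chi|\lesssim R^{-k+k\varepsilon}$ for $k\le2$.

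Applying cut-off functions to the ratios $|\bar p_I(\zeta)|^2/\rho_\infty(\zeta)^2$ gives a dilation invariant partition of unity $\kappa_I$ on $\mathbb C^n\setminus Z$. It satisfies $|\bar p_I(\zeta)|\gtrsim\rho_\infty(\zeta)$ on the support of $\kappa_I$, and $|\nabla^k\kappa_I|\lesssim(R\rho_\infty(\zeta))^{-k}$. Put $\chi_I=\chi\kappa_I$. By Lemma 2.2, on the support of $\chi_I$ we have
$$|\bar p_I(\zeta)|\gtrsim R^{-D\varepsilon},\qquad|\nabla^k\chi_I|\lesssim R^{-k+kD\varepsilon}\quad(k\le2).$$
In particular $u_I$ is smooth and subharmonic there.

Let $u=\sum\kappa_Iu_I$ on the support of $\chi$, and let $f=\chi u=\sum\chi_Iu_I$. Then
$$\Delta f\ge\operatorname{div}X-g,\qquad X=2\sum u_I\nabla\chi_I,\qquad g=\sum u_I\Delta\chi_I .$$
Write
$$X=2u\nabla\chi+2\sum(u_I-u)\nabla\chi_I,\qquad g=u\Delta\chi+\sum(u_I-u)\Delta\chi_I .$$
We have $u\lesssim\ell\log R$ by (4.2), and $|u_I-u|\lesssim R^{-\delta_0/2}$ by (4.3). Therefore
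$$\operatorname{av}_{\partial B_R}|X|\lesssim\ell R^{-1-\delta},\qquad\operatorname{av}_{\partial B_R}|g|\lesssim\ell R^{-2-\delta},$$
for some $\delta<1$.

*Step 3: integration.* Let $\mu(R)=\operatorname{av}_{\partial B_R}f$. The function $f$ vanishes near the origin. Integrating the inequality for $\Delta f$ over $B_R$ and using $\delta<2n-2$ gives $\mu'(R)\ge-C\ell R^{-1-\delta}$. Hence $\mu(R)\le\mu(T)+C\ell R^{-\delta}$.

Finally let $I$ be regular. By (4.3), $|u_I-f|\lesssim R^{-\delta_0/2}$ where $\chi=1$ and $|\bar p_I(\zeta)|\ge R^{-D\varepsilon}$. The rest of the sphere has proportion $O(R^{-\delta})$, and there we use (4.2) and the Cauchy-Schwarz inequality. After decreasing $\delta$ we get $|m_I(R)-\mu(R)|\lesssim\ell R^{-\delta}$, which completes the proof. $\square$

**Remark 4.2.** Suppose $m_I(R)\lesssim R^{-\delta}$ for all large $R$, with $\delta\le\delta_0$. Let $z/|z|$ range over a compact subset of $\{\bar p_I\ne0\}$. For large $|z|$, the function $u_I$ is subharmonic on a ball about $z$ of radius comparable to $|z|$, so $u_I(z)\lesssim|z|^{-\delta}$. Also $\det(G_I'^{-1}G_I)=1+O(|z|^{-\delta_0})$. Hence all eigenvalues of $G_I'^{-1}G_I$ are $1+O(|z|^{-\delta/2})$.

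## 5. Existence of Hermitian-Yang-Mills metrics

In this section $M$ is polystable at infinity and $H_\infty$ is a cone metric. By Theorem 3.1 we have $d_a\ge0$ and $|\sigma_a|\lesssim|z|^{d_a}$. The function $\log|\bar e|$ is smooth and harmonic on $\mathbb C^n$, and it is the sum of $c\log|z|$ and a dilation invariant function. So $c=0$ and $|\bar e|$ is constant. We scale $e$ so that $|\bar e|=1$. We use Section 4 with $\lambda=\infty$ and $H'=H_\infty$, and we fix a regular $I$.

### 5.1. A good initial metric

**Lemma 5.1.** *There is a smooth metric $H_0$ on $M$ over $\mathbb C^n\setminus S$ such that $|e|=1$, $|s_a|\le C(1+|z|)^C$, and $m_I(R)\to0$.*

*Proof.* Let $K$ be the quotient of the standard metric under the map $\mathcal O^m\to M$ given by the $s_a$. Then $|s_a|_K\le1$ and $|e|_K=1/\rho_1$. So $K_1=\rho_1^{2/r}K$ has the first two properties.

Consider the region where $|z|$ is large and $|\bar p_I(z/|z|)|>|z|^{-\delta_0/2}$. There $p_I/\bar p_I=1+o(1)$. Let $K_2$ be the metric on this region with Gram matrix $|p_I/\bar p_I|^{2/r}G_I'$ in the frame $I$. It also has the first two properties, and it has $u_I=0$.

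Interpolate linearly, using $K_2$ alone where $|z|$ is large and $|\bar p_I(z/|z|)|>2|z|^{-\delta_0/2}$. Then rescale to make $|e|=1$. By concavity of $\det^{1/r}$ this rescaling does not increase norms. Now $u_I$ vanishes outside a proportion $O(R^{-\delta})$ of $\partial B_R$. The estimate (4.2) did not use the HYM equation, so $m_I(R)\to0$. $\square$

### 5.2. The Dirichlet problem and the uniform estimate

**Proposition 5.2.** *There is an HYM metric $H$ on $M$ over $\mathbb C^n\setminus S$ with $|e|_H=1$ which is asymptotic to $H_\infty$, with error $O(R^{-\delta})$ in (1.1).*

*Proof.* Fix $T$. Exhaust $B_T\setminus S$ by smooth domains which agree with $B_T$ outside shrinking neighbourhoods of $S$. Solve the Dirichlet problem on each with boundary value $H_0$. By the maximum principle the solutions satisfy $|e|=1$ and $|s_a|\le CT^C$. So they and their inverses are locally bounded off $S$, and a subsequence converges to an HYM metric $H_T$ on $B_T\setminus S$.

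Near a point of $\partial B_T\setminus S$, the function $U$ comparing a solution with $H_0$ is uniformly bounded. It has Laplacian bounded below and vanishes on $\partial B_T$. A barrier shows that $H_T$ is continuous there, with boundary value $H_0$.

For $H_T$ the functions $W_R$ are bounded, so they extend subharmonically across $S$. Put
$$\ell=\max\Big(1,\ \sup_{2\le R\le T}Y(R)/\log R\Big)<\infty .$$
We bound $\ell$ independently of $T$. On $\partial B_{2R}$, Cramer's rule and $|\sigma_a|\lesssim|z|^{d_a}$ give
$$W_R\le u_I+C+C\big|\log|p_I^{2R}(\zeta)|\big|+C\big|\log|\bar p_I(\zeta)|\big| .$$
Apply the Poisson formula, (P), Proposition 4.1 and Lemma 5.1. This yields
$$Y(R)\le C(1+m_I(2R))\le C_1(1+\ell R^{-\delta})\qquad(R_0\le R<T/2).\tag{5.1}$$
Fix $R_1\ge R_0$ with $C_1R_1^{-\delta}\le\frac12\log2$, and let $T>2R_1$. For $R\ge T/2$ we have $Y(R)\le C\log T$. For $R\le R_1$ we have $Y(R)\le Y(R_1)+C\log R_1$. Together with (5.1) these give $\ell\le C+\ell/2$. So $\ell$ is bounded.

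A subsequence of the $H_T$ therefore converges on $\mathbb C^n\setminus S$ to an HYM metric $H$. By (5.1), $|s_a|_H\lesssim(1+|z|)^{d_a}$. By Proposition 4.1, Lemma 5.1 and Fatou's lemma, $m_J(R)\lesssim R^{-\delta}$ for every regular $J$. Remark 4.2 and (2.1) give (1.1) for the generators, with a polynomial rate. Definition 1.1(2) extends this to all of $M$. $\square$

### 5.3. The energy

**Lemma 5.3.** *The metric $H$ is admissible and has Euclidean energy growth.*

*Proof.* We bound $\int_{B_1}|F_{H^R}|^2$ uniformly for $R\ge1$. Let $K$ be the quotient metric on $M^R$ defined by the $s_a^R$, and write $H^R=Ke^\xi$. On $B_4$ we have $\xi\le C$ and $\operatorname{tr}\xi=2\log\rho_R$. By Lemma 2.2,
$$|\xi|\lesssim1+|\log\rho_R|\lesssim1+\log^+\big(1/\operatorname{dist}(\cdot,V_R)\big).\tag{5.2}$$

The metric $K$ is pulled back from a Grassmannian. With $\Theta=\sqrt{-1}\partial\bar\partial\log\rho_R^2\ge0$, it follows that off the singular set $S^R$ of $M^R$
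$$|F_K|\lesssim|\Theta|,\qquad|\operatorname{tr}(F_K^2)\wedge\omega^{n-2}|\lesssim\Theta^2\wedge\omega^{n-2}.$$
By Crofton's formula, $\Theta$ and $\Theta^2$ are there averages of algebraic cycles of bounded degree. So $\Theta$ has mass $O(t^{2n-2})$ on every ball of radius $t$, and $\Theta^2$ has bounded mass on $B_4\setminus S^R$. By (T), the $t$-neighbourhood of $V_R$ has $\Theta$-mass $O(t^2)$ and volume $O(t^4)$. Thus (5.2) gives, uniformly in $R$,
$$\int_{B_3\setminus S^R}\Theta^2\wedge\omega^{n-2}+\int_{B_3}\big(|\xi||\Theta|+|\xi|^2\big)\le C.\tag{5.3}$$

Let $F_\tau$ and $\partial_\tau$ be the curvature and the $(1,0)$-derivative of $Ke^{\tau\xi}$. The $(1,1)$-form $\gamma_\tau=\sqrt{-1}\operatorname{tr}(\partial_\tau\xi\wedge\bar\partial\xi)$ is nonnegative. From $\dot F_\tau=\bar\partial\partial_\tau\xi$ we get
$$\frac d{d\tau}\operatorname{tr}F_\tau^2=2\bar\partial\partial\operatorname{tr}(\xi F_\tau),\qquad\frac d{d\tau}\operatorname{tr}(\xi F_\tau)=\frac12\bar\partial\partial|\xi|^2-\sqrt{-1}\gamma_\tau .$$
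Consequently
$$\operatorname{tr}F_1^2-\operatorname{tr}F_0^2=2\bar\partial\partial\Big(\operatorname{tr}(\xi F_0)-\sqrt{-1}\int_0^1(1-\tau)\gamma_\tau\,d\tau\Big).$$
Since $\Lambda F_1=0$, the second derivative formula also gives
$$\int_0^1\Lambda\gamma_\tau\,d\tau\le C|\xi||\Theta|+C_0\Delta|\xi|^2$$
for a dimensional constant $C_0>0$. Moreover $\operatorname{tr}F_1^2\wedge\omega^{n-2}$ is a positive multiple of $|F_1|^2\omega^n$. Hence, for $\chi,\psi\in C_c^\infty(B_3\setminus S^R)$ with $0\le\chi\le1$ and $\psi\ge|\nabla^2\chi|$,
$$\int\chi|F_1|^2\lesssim\int\chi\,\Theta^2\wedge\omega^{n-2}+\int\big(\psi|\xi||\Theta|+|\Delta\psi||\xi|^2\big).\tag{5.4}$$

Take $\chi$ to be a fixed cut-off function for $B_1$, multiplied by a function cutting off $S^R$ at distance $t$. We can choose $\psi$ with $\psi+|\Delta\psi|\lesssim1$ except where the distance to $S^R$ is comparable to $t$. In that region $\psi\lesssim t^{-2}$ and $|\Delta\psi|\lesssim t^{-4}$.

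For fixed $R$, the region has $\Theta$-mass $O(t^4)$ and volume $O(t^6)$, because $S^R$ has codimension at least three. On it $|\xi|=O(\log(1/t))$ by the Łojasiewicz inequality. So its contribution to (5.4) is $O(t^2\log^2t)$. Let $t\to0$ and use (5.3). $\square$

### 5.4. Proof of Theorem 1.4(1)

Existence follows from Proposition 5.2 and Lemma 5.3. By Definition 1.3, each nonzero $s\in M$ has order of growth $\deg s$. Now let $s$ be any holomorphic section of polynomial growth. Its wedge products with $r-1$ generators are polynomial multiples of $e$. So $p_Is\in M$, and $s\in M$ by faithful flatness of analytic local rings over algebraic ones.

For uniqueness, let $\tilde H$ be another admissible HYM metric asymptotic to $H_\infty$. The harmonic function $\log|e|_{\tilde H}$ is at most $C-\log|p_I^R(\zeta)|$ on $\partial B_R$. By (P) it is constant, and by (1.1) it is zero.

The function $v=\log(\frac1r\operatorname{tr}(H^{-1}\tilde H))$ is nonnegative, and it is subharmonic on $\mathbb C^n$ by Theorem 3.1. The functions $v(R\zeta)$ tend to zero almost everywhere on $\partial B_1$, and they are at most $C+C|\log|p_I^R(\zeta)||$. By (P) their means tend to zero. Hence $v=0$ and $\tilde H=H$. $\square$

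## 6. Holomorphic sections of polynomial growth

### 6.1. Sections along a bubbling sequence

**Lemma 6.1.** *In the situation of Theorem 3.3, after passing to a subsequence, there are finitely many convergent sequences of holomorphic sections of $\mathcal E_i$ on a fixed neighbourhood of $0$ whose limits generate $\mathcal E_\infty$ outside an analytic set of codimension at least two.*

*Proof.* Let $v$ be a direction such that $\mathbb Cv$ meets $\Sigma$ at most in the origin near $0$. We construct $r$ sequences whose limits generate $\mathcal E_\infty$ outside a proper analytic set invariant under translation by $v$. This suffices. We can repeat the construction with a generic $v'$ that leaves no hypersurface component of the first set invariant.

*Step 1: gluing.* Choose coordinates $(b,x)\in\mathbb C^{n-1}\times\mathbb C$ with $x$ along $v$. After scaling, there is a polydisc $B\ni0$ such that $\Sigma$ misses $\bar B\times\mathbb A$, where $\mathbb A=\{1\le|x|\le3\}$. The projection $\Sigma'\subset B$ of $\Sigma\cap\{|x|<3\}$ is a proper analytic set. Fix $b_0\in B\setminus\Sigma'$.

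By Grauert's theorem, $\mathcal E_\infty$ has a holomorphic frame $f_\infty$ near $\bar B\times\mathbb A$. Multiplying it by a matrix function of $x$, we may assume that its restriction to $\{b_0\}\times\mathbb A$ extends to a frame on the disc $|x|\le3$. The curvatures are uniformly bounded near $\bar B\times\mathbb A$. So Hörmander's estimate gives holomorphic frames $f_i$ of $\mathcal E_i$ there with $f_i\to f_\infty$ smoothly.

For $i\le\infty$, glue $\mathcal E_i|_{|x|<3}$ to the trivial bundle on $1<|x|\le\infty$ using $f_i$. This gives reflexive sheaves $\mathcal F_i$ on $B\times\mathbb P^1$, framed along $x=\infty$. Let $q$ be the projection to $B$, and let $\mathcal F_i(-1)$ be the sheaf of sections vanishing at $x=\infty$.

The sheaf $\mathcal F_\infty$ is trivial on the fibre over $b_0$. Hence it is trivial on all fibres outside the proper analytic set
$$J=\Sigma'\cup\operatorname{supp}R^1q_*\mathcal F_\infty(-1).$$
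Choose coordinates $b=(w,y)$ and a smaller polydisc $B'=B''\times\{|y|<3a\}$ such that $J$ misses the closure of $\Omega=B''\times\{a<|y|<3a\}$.

Over $\bar\Omega\times\mathbb P^1$ the bundles $\mathcal F_i$ converge smoothly to $\mathcal F_\infty$. Triviality on a fibre means that $\bar\partial$ is invertible on $\mathcal F_i(-1)$ there, which is an open condition. So for large $i$ the framing at $x=\infty$ extends uniquely to a holomorphic frame $t_i$ over $\Omega\times\mathbb P^1$, and $t_i\to t_\infty$ smoothly. The frame $t_\infty$ is defined over all of $B'\setminus J$.

*Step 2: clearing the poles.* The projection $S_i'$ of $\operatorname{Sing}\mathcal F_i$ has codimension at least two in $B'$. Off $S_i'$, the complex $Rq_*\mathcal F_i(-1)$ is locally given by a generically invertible square matrix. Its determinant defines the divisor of jumping lines, and it annihilates $R^1q_*\mathcal F_i(-1)$.

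This divisor extends across $S'_i$ by the Remmert-Stein theorem, and it misses $\Omega$. It is therefore defined by a polynomial $P_i(w,y)$, monic in $y$ of some degree $N_i$, with roots in $|y|\le a$. Use the exact sequence
$$0\to q_*\mathcal F_i\to\mathcal O^r\to R^1q_*\mathcal F_i(-1).$$
It shows that the sections $\tau_i=P_it_i$ extend holomorphically over $(B'\setminus S_i')\times\mathbb P^1$. By reflexivity they extend over $B'\times\mathbb P^1$.

*Step 3: the degrees $N_i$ are bounded.* By Fubini's theorem there is a slice $\{w=w_i\}$ which misses $\operatorname{Sing}\mathcal F_i$ and on which $\int|F_{H_i}|^2\le C$. On this slice, glue $\mathcal F_i$ to the trivial bundle over $\{a<|y|\le\infty\}\times\mathbb P^1$ using $t_i$. We obtain a bundle $\hat{\mathcal F}$ on $\mathbb P^1\times\mathbb P^1$ which is trivial on $x=\infty$ and on $y=\infty$. So $c_1(\hat{\mathcal F})=0$, and the Riemann-Roch theorem gives
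$$N_i=\operatorname{length}R^1q_*\hat{\mathcal F}(-1)=-\chi(\hat{\mathcal F}(-1))=c_2(\hat{\mathcal F}).$$
Patch $H_i$ with the flat metrics of the two added charts by a fixed partition of unity. On the overlaps all the data converge smoothly. So the resulting curvature is bounded in $L^2$, and $N_i\le C$ by Chern-Weil theory. After passing to a subsequence, $P_i$ converges locally uniformly to a monic polynomial $P$.

*Step 4: convergence.* The sections $\tau_i$ are uniformly bounded on $|y|=2a$. On almost every disc $\{|y|<2a\}$ with $(w,x)$ fixed, each of them satisfies $\Delta_y\log^+|\tau_i|\ge-C|F_{H_i}|$. Therefore
$$\int_{|y|<2a}\log^+|\tau_i|\le C+C\int_{|y|<2a}|F_{H_i}| .$$
Integrating in $(w,x)$ bounds $\log^+|\tau_i|$ in $L^1$. This function is subharmonic in $\mathbb C^n$, so the $\tau_i$ are locally uniformly bounded. A subsequence converges, and the limit is $Pt_\infty$ by the identity theorem. It is a frame outside the cylinder over $J\cup\{P=0\}$. $\square$

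### 6.2. The module of sections

From now on $(\mathcal E,H)$ is an admissible HYM pair with Euclidean energy growth.

**Lemma 6.2.** *For $d\notin\frac1{r!}\mathbb Z$ there is $R(d)$ with the following property. If $R\ge R(d)$, $s\ne0$ is holomorphic on $B_{4R}$, and $\|s\|_{2R}\ge2^d\|s\|_R$, then $\|s\|_{4R}>2^d\|s\|_{2R}$.*

*Proof.* Otherwise, normalized counterexamples subconverge to a section $\sigma$ of a tangent cone with $\|\sigma\|_2=1$, $\|\sigma\|_1\le2^{-d}$ and $\|\sigma\|_4\le2^d$. Then $4^d\|\sigma\|_1^2+4^{-d}\|\sigma\|_4^2\le2\|\sigma\|_2^2$. By (3.1) this forces $\sigma$ to be homogeneous of degree $d$, which is impossible. $\square$

Let $M$ be the module of holomorphic sections of $\mathcal E$ of polynomial growth, and let $\deg$ be the order of growth. By Theorem 3.1 it makes no difference whether growth is measured by the supremum or by $\|\cdot\|_R$.

**Proposition 6.3.** *$(M,\deg)$ is a filtered module with $c=0$, and its associated sheaf is $\mathcal E$.*

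*Proof. Step 1: degrees.* Let $0\neq s\in M$ and $R>0$. By Lemma 6.2, $\log_2(\|s\|_{2^{j+1}R}/\|s\|_{2^jR})$ converges as $j\to\infty$, necessarily to $\deg s$. The normalized rescalings of $s$ subconverge to a homogeneous section of that degree. Hence $\deg s\in\frac1{r!}\mathbb Z_{\ge0}$ and $\deg(fs)=\deg f+\deg s$.

Let $d'>d$ lie outside $\frac1{r!}\mathbb Z$. Every nonzero $s\in M_{\le d}$ satisfies $\|s\|_{2R}<2^{d'}\|s\|_R$ for all $R\ge R(d')$. So families in $M_{\le d}$ that are orthonormal at scales $R_i\to\infty$ subconverge to orthonormal families in $\bigoplus_{k\le d}\Gamma_k$. In particular $\dim M_{\le d}<\infty$.

Choose a complement $L_d$ of $M_{<d}$ in $M_{\le d}$. Then
$$\|s\|_{2R}/\|s\|_R\to2^d\quad\text{as }R\to\infty,\quad\text{uniformly for }0\ne s\in L_d.\tag{6.1}$$
The upper bound was just proved. The lower bound follows from Lemma 6.2 and compactness of the set of pairs $(s,R)$ with $s$ in the unit sphere of $L_d$ and $R\in[1,2]$.

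Fix $R_i\to\infty$ defining a tangent cone for which Lemma 6.1 holds. After passing to a subsequence, orthonormal bases of each $L_d$ at scale $R_i$ converge. By (6.1) their limits span subspaces $N_d\subset\Gamma_d$, with $\dim N_d=\dim L_d$. The limit of $M_{\le d}$ is $\bigoplus_{k\le d}N_k$. Hence $N=\bigoplus N_d$ is a graded submodule of $\Gamma$.

*Step 2: there are enough sections.* We claim that
$$\dim M_{\le d}\ge\sum_{k\le d}\dim\Gamma_k-O(d^{n-2}).\tag{6.2}$$
Let $\mathcal N$ be the submodule of the stalk $\mathcal E_{\infty,0}$ generated by the limits in Lemma 6.1. The quotient has dimension at most $n-2$. By the Hilbert-Samuel theorem, the image of $\mathcal N$ under truncation to $\bigoplus_{k\le d}\Gamma_k$ has codimension $O(d^{n-2})$. Choose a space $Q$ of polynomial combinations of these limits which maps isomorphically onto the image.

Fix $d'>d$ smaller than the next element of $\frac1{r!}\mathbb Z$. By (3.1), there is a small $t$ such that $\|\sigma\|_{2t}<2^{d'}\|\sigma\|_t$ for all $0\ne\sigma\in Q$. The same combinations of the approximating sections give spaces $Q_i$ of sections of $\mathcal E$ on $B_{2tR_i}$. For large $i$ they have dimension $\dim Q$ and satisfy the same inequality at radius $tR_i$.

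Lemma 6.2 propagates this inequality to all radii $2^{-j}tR_i\ge R(d')$. Thus bases of $Q_i$ that are orthonormal on $B_{2R(d')}$ satisfy $\|s\|_R\lesssim R^{d'}$ for $2R(d')\le R\le tR_i$. They subconverge to an orthonormal family in $M_{\le d}$. This proves (6.2).

It follows that $\Gamma/N$ is supported in codimension at least two. In particular $N$ has rank $r$.

*Step 3: finite generation.* Let $N$ be generated in degrees at most $d_0$, and let $d>d_0$. The limit of the subspace $M_{<d}+\sum_jz_jM_{\le d-1}$ contains $\bigoplus_{k\le d}N_k$. By dimension, this subspace is $M_{\le d}$. So bases of the $L_d$ with $d\le d_0$ give generators $s_a$ as in Definition 1.1(2). The Hilbert function shows that $M$ has rank $r$.

Let $s_a^{(i)}$ be bases of the same spaces $L_d$ that are orthonormal for $R_i^{-d}\|\cdot\|_{R_i}$, chosen so that their rescalings converge to generators of $N$. By (6.1), the matrices relating $s_a^{(i)}$ to $s_a$, and their inverses, have norm $R_i^{o(1)}$.

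*Step 4: determinants.* The form $\operatorname{tr}F_H$ is smooth, closed and primitive, so its coefficients are harmonic. Their mean squares on $B_R$ are $O(R^{-4})$, so they vanish. Thus $\det\mathcal E$ has a holomorphic section $e$ of norm one. Write $s_I=p_Ie$. Then $p_I$ is a polynomial of degree at most $d_I$.

Let $q_{i,J}$ be the minors of the rescaled sections $R_i^{-d_a}s_a^{(i)}(R_i\,\cdot)$. Each is a linear combination of the $p_I^{R_i}$ with $d_I=d_J$, with coefficients $O(R_i^{o(1)})$. They converge to the minors of the generators of $N$. By Step 2 these limits have no common factor, and in particular they are not all zero. Hence $\deg p_I=d_I$ for some $I$.

The leading form of a common factor of the $p_I$ would divide all the limits. So the $p_I$ are coprime. Thus $M$ generates $\mathcal E$ outside codimension two, and $\mathcal E$ is the sheaf associated with $M^{**}$.

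Finally let $s\in M^{**}$. Then $fs\in M$ for some polynomial $f\neq0$. By (P), the means of $\log^+|s|$ on $\partial B_R$ are $O(\log R)$. By subharmonicity $s$ has polynomial growth. So $M=M^{**}$ is a filtered module, $e$ generates $\det M$, and $c=0$. $\square$

## 7. Proof of the main theorem

Part (1) was proved in Section 5. Part (2) will follow from the next proposition, in which we keep the notation of Section 6.2.

**Proposition 7.1.** *$M$ is polystable at infinity, and $H$ is asymptotic to a cone metric.*

*Proof.* We apply Section 4 with $H'=H^\lambda$ and $1\le\lambda\le2$. The hypotheses of Proposition 4.1 hold for every $T$, with constants independent of $\lambda$ and $T$, because $s_a$ has order of growth $d_a$.

**Claim.** *For each $\lambda$ and each regular $I$, we have $m_I(R_i)\to0$.*

Choose $J$ such that $q_{i,J}$ has a nonzero limit. Let $u^{(i)}$ be the function $U$ formed from the frame $(s_a^{(i)})_{a\in J}$ of $M$ and the corresponding frame of $M^\lambda$. Rescale $\partial B_{R_i}$ to the unit sphere.

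The two Gram matrices are then uniformly bounded. They converge almost everywhere to the same limit, because the limiting sections are homogeneous of degrees $d_a$. Their determinants are $|q_{i,J}(\zeta)|^2$ and $|\lambda^{-d_J}q_{i,J}(\lambda\zeta)|^2$. By (P), the functions $u^{(i)}$ are bounded in $L^2$, and so their means tend to zero.

Fix a small $\varepsilon>0$, and consider the points where $|\bar p_I|$ and $|q_{i,J}|$ are at least $R_i^{-\varepsilon}$. The changes from the frame $I$ to the new frame, in $M$ and in $M^\lambda$, have norm $O(R_i^{C\varepsilon})$. The same holds for their inverses. By (2.1) they differ by $O(R_i^{C\varepsilon-\delta_0})$. So (4.1) gives $|u_I-u^{(i)}|\lesssim R_i^{-\delta_0/2}$ at these points. The remaining points have measure $O(R_i^{-\delta})$, and there we use (4.2). This proves the claim.

Proposition 4.1 with $T=R_i\to\infty$ now gives $m_I(R)\lesssim R^{-\delta}$, uniformly in $\lambda\in[1,2]$. Let $G_I^R$ be the Gram matrix of $(s_a^R)_{a\in I}$ for $H^R$. By Remark 4.2, on compact subsets of $\{\bar p_I\ne0\}\setminus\{0\}$ the eigenvalues of $(G_I^{\lambda R})^{-1}G_I^R$ are $1+O(R^{-\delta/2})$. This error is summable over dyadic scales. So $G_I^R$ converges as $R\to\infty$ to a positive definite matrix. By Cramer's rule, all the products $H^R(s_a^R,s_b^R)$ converge locally uniformly on $\mathbb C^n\setminus Z$.

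Next we show that $R^{-d_a}\|s_a\|_R$ is bounded for $R\geq1$. Suppose it tends to infinity along some sequence. Then the normalized rescalings of $s_a$ subconverge to a nonzero section of a tangent cone. By the previous paragraph this section vanishes off $Z\cup\Sigma$, a contradiction. Hence $|s|\lesssim(1+|z|)^{\deg s}$ for all $s\in M$.

After passing to a subsequence, $s_a^{R_i}$ converges to a section $\sigma_a'\in\Gamma_{d_a}$. Suppose $\sum f_a\sigma_a=0$ is a homogeneous relation of degree $d$. Then $\deg\sum f_as_a<d$, and so $\sum f_a\sigma'_a=0$. Thus $\sigma_a\mapsto\sigma_a'$ defines a graded homomorphism $\operatorname{Gr}M\to\Gamma$.

With respect to the limit of $e$, the minors of the $\sigma'_a$ are the $\bar p_I$. These are coprime by Lemma 2.1. So the homomorphism is an isomorphism outside codimension two, and $(\operatorname{Gr}M)^{**}\cong\Gamma$ as graded modules. Therefore $M$ is polystable at infinity. The metric of the tangent cone becomes a cone metric $H_\infty$, and the convergence of the Gram matrices is (1.1). $\square$

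*Proof of Theorem 1.4(2) and Corollary 1.5.* By Propositions 6.3 and 7.1, and by the uniqueness in part (1), $(\mathcal E,H)$ is the pair associated with $(M,\deg,H_\infty)$. The triple is determined by the pair: $M$ and $\deg$ are given by growth, and $H_\infty$ by (1.1). By Theorem 3.2 the Gram matrices $G_I^R$ converge smoothly on $\{\bar p_I\neq0\}\setminus\{0\}$. So every tangent cone at infinity is $((\operatorname{Gr}M)^{**},H_\infty)$. The corollary follows. $\square$

## 8. Discussion

### 8.1. Examples

**Example 8.1.** Let $f,g$ be polynomials of degree $k\ge1$ with coprime leading forms $\bar f,\bar g$. Let $q$ be a polynomial of degree less than $2k$ such that $\{f=g=q=0\}$ has codimension at least three. Let $M$ have generators $s_1,s_2,s_3$ of degrees $0,k,k$ and the single relation
$$qs_1+fs_2+gs_3=0 .$$
Then $M$ is reflexive, and $\operatorname{Gr}M\cong A\oplus(\bar f,\bar g)$ has double dual $A^2$. Theorem 1.4 gives an $SU(2)$ HYM connection whose tangent cone at infinity is flat. The connection itself is not flat, since $\operatorname{Gr}M$ is not free.

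For $q=1$ the connection is smooth. If $n\ge3$, the monotonicity formula shows that its rescaled energy concentrates at infinity, necessarily along $\{\bar f=\bar g=0\}$. For $n=3$ and $(f,g,q)=(z_1,z_2,z_3)$, we obtain the sheaf and the asymptotic cone of the example in [L].

**Example 8.2.** Let $\mathcal G$ be a semistable bundle of slope zero on $\mathbb P^{n-1}$ which is not polystable. One example is a locally free extension $0\to\mathcal O\to\mathcal G\to\mathcal I_p\to0$ on $\mathbb P^2$. Give $M=\bigoplus_kH^0(\mathcal G(k))$ its natural degree function. By Corollary 1.5, no admissible HYM metric with Euclidean energy growth has these orders of growth. In contrast, the same sheaf occurs as an isolated singularity of an HYM connection [CS1].

### 8.2. Some problems for further study

The proof of Proposition 4.1 uses the exact dilations of $\mathbb C^n$. We have not treated general asymptotically conical Kähler manifolds, where one expects the same classification. It would also be interesting to determine, from an algebraic family of stable sheaves, which filtered modules occur as its bubbles.
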